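\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{example*}{Example}

\newcommand{\pd}[1]{\operatorname{pd}\!\left(#1\right)}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\p}[1]{\mathbb{P}^{#1}}
\newcommand{\case}[1]{\medskip\noindent\underline{#1}~\ }
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Sharp bound on the number of variables\\ of a prime ideal of quadrics with linear syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $I$ be a prime ideal of height $c\geq 2$ in a polynomial ring $R$ over an algebraically closed field of characteristic zero, generated by quadrics with linear first syzygies. We prove that its generators can be written in $3c$ linear forms, with exactly two exceptions, given by the Grassmannian $G(2,5)$ and the spinor tenfold. The bound is attained for every $c$. In particular, $R/I$ has projective dimension less than $3c$, and the two-thirds threshold of Hartshorne's conjecture holds for these varieties with no assumption on their singularities: beyond it, they are cones.
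\end{abstract}

\section{Introduction}

In what follows $k$ is an algebraically closed field of characteristic zero, $R=k[X_1,\ldots,X_n]$ with $n$ arbitrary, and ideals of $R$ are homogeneous.

Stillman asked whether the projective dimension of an ideal can be bounded using only the number and the degrees of its generators. Engheta \cite{e} obtained the bound 36 for three cubics, Mantero and McCullough \cite{mm} lowered it to the optimal value 5, and Ananyan and Hochster \cite{ah1} proved that a bound always exists. The general bounds are very large. The small ones, from \cite{e} to the recent work \cite{gmm}, rely on the classification of primes of low multiplicity, which shows that the relevant primes live in few variables. As noted at the end of \cite{gmm}, the lack of such results for other primes is an obstacle to going further. This leads to the following question.

\begin{question}\label{q}
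In how many linear forms can the generators of a prime ideal of height $c$ be written?
\end{question}

Complete intersections show that some hypothesis is needed. For smooth varieties the expected answer is Hartshorne's conjecture \cite{h}: a smooth variety of codimension $c$ in $\p{n-1}$ is a complete intersection once $n>3c+1$. Ionescu and Russo \cite{ir} proved this for smooth varieties cut out by quadrics. They also showed that the only such varieties with $n=3c+1$ which are not complete intersections are the Grassmannian $G(2,5)\subset\p9$ and the spinor tenfold $S_{10}\subset\p{15}$. Watanabe \cite{w} treated the smooth case $n=3c$. Earlier results of Landsberg \cite{l1} allow singularities, but require the singular locus to be small.

Nothing is known in advance about the singularities of the primes met in commutative algebra. Here we answer Question~\ref{q} under a hypothesis on syzygies alone. An ideal generated by quadrics satisfies Vermeire's \emph{condition} $(K_2)$, see \cite{v}, if the Koszul relations among its generators are $R$-linear combinations of linear syzygies. This says that the product of any two elements of $\operatorname{Tor}_1^R(R/I,k)$ is zero. It holds whenever the first syzygies are generated by linear ones, and so for every variety with the Green-Lazarsfeld property $N_2$.

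\begin{thm}\label{thm:main}
Let $I\subset R$ be a prime ideal of height $c\geq2$ which is generated by quadrics and satisfies $(K_2)$. Then the quadrics in $I$ can be written in $3c$ linear forms, unless $I$ defines $G(2,5)$, or $S_{10}$, or a cone over one of these.
\end{thm}

The two exceptions have $c=3$ and $c=5$ and need $3c+1$ variables. In Section~\ref{section:examples} we give a linearly presented prime that needs $3c$ variables for each $c\geq2$. We also show that a primary ideal with a linear resolution may need $c^2$.

The exceptions are Cohen-Macaulay, and a graded domain other than $k$ has positive depth. Hence we obtain the following.

\begin{cor}\label{cor}
Let $I$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item[(a)] $\pd{R/I}\leq 3c-1$, whatever the number of generators of $I$.
\item[(b)] If the variety in $\p{n-1}$ defined by $I$ has dimension greater than $\frac23(n-1)$, then it is a cone. If its dimension equals $\frac23(n-1)$, then it is a cone, $G(2,5)$, or $S_{10}$.
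\end{enumerate}
\end{cor}

For comparison, $I$ can have as many as $g=\binom{c+1}2$ generators, and the bound of \cite{ah2} for $g$ quadrics is $2^{g+1}(g-2)+4$. Caviglia and De Stefani \cite{cd1,cd2} bound individual graded Betti numbers of primes in terms of the height. We know of no earlier bound linear in $c$ for the number of variables or for the projective dimension in this setting. The theorem applies, for instance, to every arithmetically Cohen-Macaulay variety of codimension at least two with a smooth curve section of genus $\gamma$ and degree at least $2\gamma+3$, since such a curve has property $N_2$ by \cite{g}. We do not claim that Corollary~\ref{cor}(a) is sharp, and our result does not address Hartshorne's conjecture for equations of higher degree.

The proof starts from known ideas. By \cite{v}, condition $(K_2)$ forces two general points of the variety to lie on a quadric contained in it. That quadric acts through its Clifford algebra, as in the work of Landsberg \cite{l2} on secant defective manifolds; compare Russo's divisibility theorem \cite{r}. If the quadric is smooth, the size of a Clifford module gives the bound. On a singular variety the quadric may have a large vertex, which the Clifford algebra does not control. The main new step is Proposition~\ref{prop:key}, an inequality for linear subspaces of the variety, which we apply to this vertex.

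\subsection{Preliminaries}

{\bf Notation.} Fix $I$ as in Theorem~\ref{thm:main}. Put $V=k^n$ and $U=(I_2)^*$. Let $V\times V\to U$, $(x,y)\mapsto xy$, be the symmetric bilinear map for which $x^2$ is evaluation at $x$. The affine cone defined by $I$ and its tangent spaces are
\[
X=\{x\in V: x^2=0\},\qquad T_p=\{v\in V: pv=0\}.
\]
The cone $X$ is irreducible and spans $V$, and $T_p$ has codimension $c$ for general $p\in X$. For subspaces $A,B\subseteq V$ we write $AB$ for the span of the products.

The quadrics in $I$ are functions on $V/V_0$, where $V_0=\{v: vV=0\}$. Passing to this quotient preserves our hypotheses, so \emph{we assume from now on that $V_0=0$}. Our task is then to bound $n$. Since $X$ spans $V$, a fixed nonzero vector does not lie in $T_p$ for general $p$.

A general tuple of points of $X$ is one in a sufficiently small dense open subset of $X\times\cdots\times X$, which we take to be stable under permutations. All the dimensions considered below are constructible functions of the points, hence constant on such a set. By generic smoothness, the image of $X$ under a linear map has the same dimension as the image of a general $T_p$. If this dimension is one, the image of $X$ is a line, and so the linear map has rank one.

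Let $U'$ be the quotient of $V\otimes U$ by the span of the tensors $x\otimes x^2$, and write $x*u$ for the class of $x\otimes u$. The dual of $U'$ is the space of linear syzygies of $I$. Polarizing $x*x^2=0$ gives
\begin{equation}\label{eqn:jacobi}
x*(yz)+y*(zx)+z*(xy)=0 .
\end{equation}
(These products are the first brackets of the homotopy Lie algebra of $R/I$, cf.\ \cite{a}, but only \eqref{eqn:jacobi} is needed.) In this language $(K_2)$ says that for each alternating form $\omega$ on $U$ there is a linear map $V\to (U')^*$, $x\mapsto\sigma_x$, such that
\begin{equation}\label{eqn:K}
\sigma_x(x*u)=\omega(x^2,u)\qquad\text{for all } x\in V,\ u\in U.
\end{equation}

\begin{lemma}\label{lemma:basic}\mbox{}
\begin{enumerate}
\item[(a)] If $x^2\neq0$ and $x*u=0$, then $u\in kx^2$.
\item[(b)] For $z\in X$ and $y,y'\in V$ one has $\sigma_z(y*(y'z))=2\,\omega(yz,y'z)$. In particular, if $y*(y'z)=0$, then $yz$ and $y'z$ are linearly dependent.
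\item[(c)] If $y\neq0$, then $\dim yV\geq2$.
\item[(d)] If $E\subseteq V$ is a subspace and $p\in X$ is general, then $(E\cap T_p)\,T_p\subseteq Ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate from \eqref{eqn:K}. For (b), polarize \eqref{eqn:K} to get $\sigma_y(z*u)+\sigma_z(y*u)=2\omega(yz,u)$. Take $u=y'z$ and note that $2z*(y'z)=-y'*z^2=0$.

For (c), suppose $yV=ku$ with $u\ne0$. For general $z\in X$ the vector $u$ is a multiple of $yz$, so $z*u=0$. Hence $V*u=0$. Now (a) gives $\dim U=1$, contrary to $c\geq2$.

For (d), the spaces $E\cap T_z$ form a vector bundle near $p$. Extend $y\in E\cap T_p$ to a section $y(z)$ and differentiate $y(z)z=0$ along $v\in T_p$. This gives $yv=-(\partial_vy)\,p\in Ep$.
\end{proof}

\section{The number of variables of a prime with linear syzygies}

Let $p_1,p_2\in X$ be general, with tangent spaces $T_1,T_2$, and set
\[
\varepsilon=\codim(T_1+T_2),\qquad D=T_1\cap T_2,\qquad F=kp_1+kp_2+D .
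\]
By Terracini's lemma, $\varepsilon$ is the codimension of the secant variety. We will see that $I$ restricts on $F$ to the ideal of a single quadratic form $Q$. Theorem~\ref{thm:main} follows from the next statement, whose proof occupies this section.

\begin{thm}\label{thm:cases}
With the above notation, the following hold.
\begin{enumerate}
\item[(a)] If $\varepsilon>0$, then $n\leq3c$.
\item[(b)] If $\varepsilon=0$ and $Q$ is degenerate, then $n\leq 3c$.
\item[(c)] If $\varepsilon=0$ and $Q$ is nondegenerate, then either $n\leq3c$, or $X$ is the affine cone over $G(2,5)$ or $S_{10}$.
\end{enumerate}
\end{thm}

\subsection{Linear subspaces}

Throughout this subsection $W$ is a linear subspace contained in $X$, so that $WW=0$. By \eqref{eqn:jacobi},
\begin{equation}\label{eqn:alt}
y*(y'z)=-\,y'*(yz)\qquad\text{for } y,y'\in W,\ z\in V.
\end{equation}
To a subspace $A\subseteq W$ we attach two spaces of linear forms on $V$:
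\begin{align*}
H(A)&=\operatorname{span}\{\,z\mapsto\alpha(yz)\ :\ y\in A,\ \alpha\in U^*\},\\
G(A)&=\operatorname{span}\{\,z\mapsto\sigma(y*(y'z))\ :\ y,y'\in A,\ \sigma\in (U')^*\}.
\end{align*}
Let $H_p(A)$ be the space of forms in $H(A)$ which vanish on $T_p$. The first lemma uses that the quadrics have no zeros outside the irreducible variety $X$.

\begin{lemma}\label{lemma:rank}
If $W\neq0$ and $p$ is general, then the restriction of $H(W)$ to $T_p$ has dimension at least $\dim Wp+1$.
\end{lemma}

\begin{proof}
The zero set of $H(W)$ is $W^\perp=\{z: Wz=0\}$, which contains $W$. Let $e$ be the dimension of the image of $X$ in $V/W^\perp$ and let $s=\dim Wp\geq1$. We must show $e>s$. By Lemma~\ref{lemma:basic}(c) we have $\dim V/W^\perp\geq2$, so $e\geq2$. We may therefore assume $s\geq2$.

The fiber $\Phi=X\cap(p+W^\perp)$ has dimension at least $\dim X-e$. For $\xi\in\Phi$ and $w\in W$ we have $(\xi+w)^2=2w\xi=2wp$. So $(\xi,w)\mapsto\xi+w-p$ maps $\Phi\times W$ into
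\[
Y=\{z\in W^\perp: z^2+2pz\in Wp\},
\]
and the image point determines $wp$. Thus $\dim Y\geq\dim X-e+s$. Homogenizing the equations of $Y$ and setting the new variable to zero, we find that $Y_0=\{z\in W^\perp: z^2\in Wp\}$ has dimension at least $\dim Y$.

Let $z\in Y_0$, say $z^2=yp$ with $y\in W$. For each $y'\in W$ we have
\[
y'*(yp)=y'*z^2=-2z*(y'z)=0,
\]
so $yp$ and $y'p$ are dependent by Lemma~\ref{lemma:basic}(b). As $s\geq2$, this forces $yp=0$. Hence $Y_0$ lies in $X\cap W^\perp$, a proper closed subset of $X$. It follows that $\dim X-e+s<\dim X$.
\end{proof}

\begin{lemma}\label{lemma:adjacent}
Write $A_p=W\cap T_p$. Suppose that $\dim A_p=a\geq2$ and $\dim A_p\,p'\leq1$ for general $p,p'\in X$. Then there is a subspace $W^+\subseteq W$ such that $A_p\subset W^+$ and $\dim W^+p=1$ for general $p$. If $\alpha\in U^*$ vanishes on $W^+p$ but not on $W^+V$, then $y\mapsto\alpha(y\,\cdot\,)$ embeds $A_p$ in $H_p(A_p)$. In particular $a\leq\dim H_p(A_p)$.
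\end{lemma}

\begin{proof}
For general $p,p',p''$ the spaces $A_p,A_{p'},A_{p''}$ meet pairwise in dimension $a-1$. The nonzero space $A_{p'}\cap A_{p''}$ is not contained in $T_p$, so the hyperplanes $A_p\cap A_{p'}$ and $A_p\cap A_{p''}$ of $A_p$ are distinct. Hence $A_p$ lies in $W^+=A_{p'}+A_{p''}$, which has dimension $a+1$.

For general $z\in X$ the form $\alpha$ is nonzero on the line $W^+z$. So if $y\in A_p$ and $\alpha(yV)=0$, then $yz=0$ for general $z$, and $y=0$. Moreover $A_pT_p\subseteq W^+p$ by Lemma~\ref{lemma:basic}(d), so $\alpha(y\,\cdot\,)$ vanishes on $T_p$. Such an $\alpha$ exists by Lemma~\ref{lemma:basic}(c).
\end{proof}

By Lemma~\ref{lemma:basic}(b), the hypothesis $\dim A_p\,p'\leq 1$ holds whenever $G(A_p)=0$.

\begin{prop}\label{prop:key}
Let $W\subseteq X$ be a linear subspace, let $p\in X$ be general, and put $A=W\cap T_p$. Then $G(A)$ vanishes on $T_p$, and
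\[
\dim A\ \leq\ 1+\dim H_p(A)+\dim G(A).
\]
\end{prop}

\begin{proof}
Let $y,y'\in A$ and $v\in T_p$. By Lemma~\ref{lemma:basic}(d), $y'v=wp$ for some $w\in W$. Then $y*(y'v)=-w*(yp)=0$ by \eqref{eqn:alt}. This is the first assertion.

We prove the inequality by induction on $\dim W$, and may assume $a=\dim A>0$. For $0\neq y\in A$ the function $z\mapsto yz$ on $X$ is nonzero and vanishes at $p$. Its leading form at $p$ is a homogeneous polynomial map $\bar y\colon T_p\to U$. These maps span a graded space $\bar A=\bar A_1\oplus\bar A_2\oplus\cdots$ of dimension $a$. We need two facts.
\begin{enumerate}
\item[(i)] $\partial_v\bar A_d\subseteq\bar A_{d-1}$ for $v\in T_p$ and $d\geq2$.
\item[(ii)] For nonzero $y,y'\in A$ and an alternating form $\omega$ on $U$, the polynomial $\omega(\bar y,\bar y')$ is zero or the leading form at $p$ of an element of $G(A)$, viewed as a function on $X$.
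\end{enumerate}

Fact (i) is the usual prolongation property of fundamental forms, cf.\ \cite{gh}. As $p$ is general, the spaces of those $y\in W$ for which $z'\mapsto yz'$ vanishes to order at least $d$ at $z$ form a vector bundle for $z$ near $p$. Given $y$ with $\deg \bar y=d$, extend it to a section $y(z)$. In local coordinates on $X$ we have $\partial_{z'}^\mu\big(y(z)z'\big)|_{z'=z}=0$ for $|\mu|<d$. Differentiating in $z$ along $v$ shows that $z'\mapsto(\partial_vy)z'$ vanishes to order at least $d-1$ at $p$, and that its term of degree $d-1$ is $-\partial_v\bar y$.

For (ii), let $d,d'$ be the degrees of $\bar y,\bar y'$. Choose $w_i\in W$ such that the $w_iz$ form a basis of $Wz$ for $z\in X$ near $p$. Then $yz=\sum f_i\,w_iz$ and $y'z=\sum f'_i\,w_iz$, with functions $f_i$ and $f_i'$ vanishing at $p$ to order at least $d$ and $d'$. By \eqref{eqn:alt},
\[
y*(y'z)=\sum_{i,l} f_if'_l\ w_i*(w_lz),
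\]
which vanishes to order at least $d+d'$. So the element $z\mapsto\sigma_p(y*(y'z))$ of $G(A)$ differs from $\sigma_z(y*(y'z))=2\omega(yz,y'z)$ by terms of order greater than $d+d'$. This proves (ii).

For $v\in T_p$ define $M(v)\colon A\to U$ by $y\mapsto yv$. Let $r$ be the rank of $M(v)$ for general $v$, and let $j$ be the rank of the linear map $v\mapsto M(v)$. Thus $j=\dim H(A)-\dim H_p(A)$. By (i) we have $\bar A_1\neq0$, so $r,j\geq1$. There are three cases.

\case{$r\geq3$ or $j=1$.}
Take a second general point $p'$ and put $W'=W\cap T_{p'}$ and $A'=W'\cap T_p=A\cap T_{p'}$. The induction hypothesis applies to $W'\subsetneq W$. With $s=\dim A/A'=\dim Ap'$, it suffices to show
\begin{equation}\label{eqn:step}
\dim H_p(A)/H_p(A')+\dim G(A)/G(A')\ \geq\ s.
\end{equation}
Since $A'$ is symmetric in $p$ and $p'$, the restrictions of $H(A')$ to $T_p$ and to $T_{p'}$ have the same dimension $j'$. Lemma~\ref{lemma:rank}, applied to $A$ and $p'$, gives $\dim H(A)-\dim H(A')\geq s+1-j'$. Therefore
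\[
\dim H_p(A)/H_p(A')=(\dim H(A)-j)-(\dim H(A')-j')\ \geq\ s+1-j.
\]
This proves \eqref{eqn:step} if $j=1$.

Suppose $r\geq3$. A matrix of rank at least three is determined up to sign by its $2\times2$ minors. So $j$ of the minors of $M(v)$ are algebraically independent functions of $v$. By (ii) they are leading forms of elements of $G(A)$, and these elements are then algebraically independent on $X$. Hence the restriction of $G(A)$ to $T_{p'}$ has dimension at least $j$. On the other hand $G(A')$ vanishes on $T_{p'}$, by the first assertion applied to $A$ and $p'$. So $\dim G(A)/G(A')\geq j$, and \eqref{eqn:step} follows.

\case{$r=2$.}
Choose $\lambda\colon U\to k^2$ which is bijective on the image of $M(v)$ for general $v$. Composition with $\lambda$ is injective on $\bar A_1$, hence on $\bar A$ by (i). So $\lambda\bar A$ is an $a$-dimensional $k$-subspace of $K^2$, where $K$ is the function field of $T_p$, and it spans $K^2$ over $K$. Fix $0\neq\eta\in\lambda\bar A$ and put
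\[
E_1=\{f\in K: f\eta\in\lambda\bar A\},\qquad E_2=\{\det(\eta,\eta'):\eta'\in\lambda\bar A\}.
\]
Both spaces are nonzero, and $\dim E_1+\dim E_2=a$. Clearing denominators and comparing leading monomials gives $\dim E_1E_2\geq a-1$. Since $f\det(\eta,\eta')=\det(f\eta,\eta')$, fact (ii) places $E_1E_2$ in the span of the leading forms of $G(A)$. Thus $\dim G(A)\geq a-1$.

\case{$r=1$ and $j\geq2$.}
The nonzero members of a linear space of maps of rank at most one have a common kernel or a common image. If the $M(v)$ have a common kernel, then $\bar A_1$ is spanned by one linear map $\eta$, of rank $j$. For $\zeta\in\bar A_2$, fact (i) gives $\partial_v\zeta=\ell(v)\eta$ with $\ell$ linear. The symmetry $\ell(v)\eta(v')=\ell(v')\eta(v)$ forces $\ell=0$, because $j\geq2$. So $\bar A_2=0$, and $a=1$ by (i).

If the $M(v)$ have a common image, then $A_zT_z$ is a line for $z$ near $p$, where $A_z=W\cap T_z$. By Lemma~\ref{lemma:basic}(d) this line is spanned by $w(z)z$, for a regular function $w$ with values in $W$. Let $y_1,\ldots,y_a$ be a local frame of the bundle $A_z$, and define one-forms $\tau_i$ by $y_iv=\tau_i(v)\,wz$ for $v\in T_z$. Differentiating $y_iz=0$ gives $dy_i\equiv-\tau_i\,w$ modulo $A_z$. Differentiating again gives $\tau_i\wedge dw\equiv0$ modulo $B_z=A_z+kw(z)$. Two of the $\tau_i$ are independent, since $j\geq2$, so $dw\equiv0$ modulo $B_z$. Thus the sections of $B_z$ are closed under differentiation, and $B_z$ is a constant subspace $B$ of $W$. Now $\dim A\,p'\leq\dim Bp'=1$ for general $p'$, and Lemma~\ref{lemma:adjacent} gives $a\leq\max\{1,\dim H_p(A)\}$.
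\end{proof}

\subsection{The general secant line}

We return to $p_1,p_2$ and $F$. Put $x=p_1+p_2$ and $t=x^2=2p_1p_2\neq0$. The next lemma is a form of Vermeire's observation \cite{v}.

\begin{lemma}\label{lemma:F}
$F=\{y: xy\in kt\}=\{y: y*t=0\}$, and $FF=kt$.
\end{lemma}

\begin{proof}
Since $y*t=-2x*(xy)$, the last two sets agree by Lemma~\ref{lemma:basic}(a). Call this space $F'$; it contains $F$. For $y,y'\in F'$ we have $x*(yy')=-y*(xy')-y'*(xy)=0$, so $yy'\in kt$. In particular $yp_1,yp_2\in kt$, so $y$ differs from an element of $D$ by a combination of $p_1$ and $p_2$.
\end{proof}

Define $Q$ by $yy'=Q(y,y')\,t$ for $y,y'\in F$. Then $Q(x,x)=1$, and $F$ is the orthogonal sum of $D$ and the hyperbolic plane $kp_1+kp_2$. Let $N\subseteq D$ be the radical of $Q$; it is a linear subspace of $X$. Put
\[
Z=(T_1+T_2)/F=Z_1\oplus Z_2,\qquad Z_i=T_i/(kp_i+D).
\]
We have $Z\neq0$. Otherwise $p_1T_2\subseteq kt$ for general $p_2$, and the linear map $z\mapsto p_1z$ would have rank one, whereas its rank is $c$. By Lemma~\ref{lemma:F}, the maps $z\mapsto xz \bmod kt$ and $z\mapsto z*t$ are well defined and injective on $V/F$.

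\begin{lemma}\label{lemma:clifford}
For $y\in F$ there is a unique endomorphism $L_y$ of $Z$ with $yz\equiv x\,L_yz$ modulo $kt$. One has $L_x=1$, and if $y\in D$ then $L_yZ_1\subseteq Z_2$ and $L_yZ_2\subseteq Z_1$. With $y^\sharp=2Q(x,y)x-y$,
\begin{equation}\label{eqn:clifford}
y*(y'z)=-\tfrac12\,(L_{y^\sharp}L_{y'}z)*t,\qquad L_{y^\sharp}L_y=Q(y,y)
\end{equation}
for all $y,y'\in F$ and $z\in Z$.
\end{lemma}

\begin{proof}
For $y=p_1$ and $y=p_2$ take the projections onto $Z_2$ and $Z_1$. For $y\in D$, Lemma~\ref{lemma:basic}(d) with $E=T_2$ gives $yT_1\subseteq p_1T_2=xT_2$, and likewise $yT_2\subseteq xT_1$. This defines $L_y$. By \eqref{eqn:jacobi},
\[
y*(xz)=-x*(x\,L_yz)-z*(xy)=\tfrac12(L_yz)*t-Q(x,y)\,z*t=-\tfrac12(L_{y^\sharp}z)*t .
\]
Replacing $z$ by $L_{y'}z$ gives the first formula, because $y*t=0$. The second follows from the first and $2y*(yz)=-z*y^2=-Q(y,y)\,z*t$.
\end{proof}

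In particular $L_y^2=-Q(y,y)$ whenever $Q(x,y)=0$, for instance when $y\in D$.

Now take a third general point $p=p_3$, with tangent space $T=T_3$. Denote the images of $p$ and $T$ in $V/F$ by $[p]$ and $[T]$; note that $[p]\neq0$. Set
\[
A=N\cap T,\qquad a=\dim A,\qquad \kappa=\dim\,(F\cap T)/A,\qquad b=\dim V/(T+F).
\]
We have $\codim F=2c-\varepsilon-2$ and $\dim F=(a+\kappa)+(c-b)$. Hence
\begin{equation}\label{eqn:count}
n=3c-2-\varepsilon+(a-b)+\kappa .
\end{equation}
Also $\dim H_p(A)\leq b$, since $H(A)$ vanishes on $F$.

\begin{lemma}\label{lemma:third}\mbox{}
\begin{enumerate}
\item[(a)] $Q$ vanishes on $F\cap T$, and $y*(y'v)\in k\,(p*t)$ for $y,y'\in F\cap T$ and $v\in T$.
\item[(b)] Let $Z'\subseteq Z$ be a nonzero subspace which is stable under all $L_y$ and does not contain $[p]$. Then the image of $Z'$ in $V/(T+F)$ has dimension at least $\kappa-2$.
\end{enumerate}
\end{lemma}

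\begin{proof}
(a) By \eqref{eqn:jacobi}, $Q(y,y')\,p*t=p*(yy')=0$, and $p*t\neq0$. Next, $y'v=wp$ for some $w\in F$ by Lemma~\ref{lemma:basic}(d), and $y*(wp)=-p*(yw)=-Q(y,w)\,p*t$.

(b) We may assume $\kappa\geq3$. Let $y\in F$ act on $Z'\oplus Z'$ by $L_y$ from the first summand to the second and by $L_{y^\sharp}$ from the second to the first. By \eqref{eqn:clifford} this is a $\mathbb Z/2$-graded module over the Clifford algebra of $Q$. Choose $y_1,\ldots,y_\kappa\in F\cap T$ independent modulo $N$. By (a) they act as anticommuting operators $\gamma_1,\ldots,\gamma_\kappa$ of square zero.

There are $y_i^*\in F$ with $Q(y_i^*,y_l)=\delta_{il}$. Taking graded commutators with their operators removes the factors of $\gamma_1\cdots\gamma_\kappa$ one at a time, so this product is nonzero. Pick a homogeneous vector $\xi$ which it does not kill. The vectors $\gamma_J\xi$, for $J\subseteq\{1,\ldots,\kappa\}$, are then independent. Half of those with $J\subseteq\{3,\ldots,\kappa\}$ lie in the first summand, where $\gamma_1\gamma_2$ acts as $\theta=L_{y_1^\sharp}L_{y_2}$. So $\theta$ has rank at least $2^{\kappa-3}\geq\kappa-2$ on $Z'$. By (a) and \eqref{eqn:clifford}, $\theta$ maps $Z'\cap[T]$ into $Z'\cap k[p]=0$. The claim follows.
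\end{proof}

\subsection{The secant variety does not fill the space}

We prove Theorem~\ref{thm:cases}(a). Here $\varepsilon>0$, so $p_3\notin T_1+T_2$. Put $D_3=T_1\cap T_2\cap T_3$. We claim that
\begin{equation}\label{eqn:vanish}
y*(y'v)=0\qquad\text{for } y,y'\in D_3,\ v\in T_1+T_2+T_3 .
\end{equation}
By symmetry we may take $v\in T_1$. Lemma~\ref{lemma:third}(a), with $p_1$ and $p_3$ interchanged, shows that $y*(y'v)$ is a multiple of $p_1*(p_2p_3)$. By Lemma~\ref{lemma:clifford} it also lies in $T_1*(p_1p_2)$. If it is nonzero, then for some $z\in T_1$ we have
\[
p_1*(p_2p_3)=z*(p_1p_2)=-\,p_1*(p_2z).
\]
So $u=p_2(p_3+z)$ satisfies $p_1*u=0$. Also $p_2*u=0$, since $p_2^2=0$. Thus $x*u=0$, and $u=\mu\,p_1p_2$ for a scalar $\mu$ by Lemma~\ref{lemma:basic}(a). But then $p_3+z-\mu p_1\in T_2$, so $p_3\in T_1+T_2$. This contradiction proves \eqref{eqn:vanish}.

We draw two consequences. First, $L_yL_{y'}=0$ for $y,y'\in D_3$. If $y,y'$ were independent modulo $N$, we could choose $y^*\in D$ with $Q(y^*,y)=1$ and $Q(y^*,y')=0$, and obtain
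\[
0=L_{y^*}L_yL_{y'}-L_yL_{y'}L_{y^*}=-2L_{y'} .
\]
As $Z\neq0$, the Clifford relations on $D$ would then give $y'\in N$, a contradiction. So $\dim D_3/A\leq1$, and therefore $\kappa\leq3$.

Second, $\dim G(A)\leq\varepsilon'$, where $\varepsilon'=\codim(T_1+T_2+T_3)<\varepsilon$. Proposition~\ref{prop:key} with $W=N$ gives $a\leq1+b+\varepsilon'$, and \eqref{eqn:count} yields
\[
n\leq 3c+2-(\varepsilon-\varepsilon').
\]
We are done if $\varepsilon-\varepsilon'\geq2$. If $\varepsilon-\varepsilon'=1$, the image of $X$ in $V/(T_1+T_2)$ is a line. Then $\varepsilon=1$ and $\varepsilon'=0$, so $G(A)=0$, and Lemma~\ref{lemma:adjacent} gives $a\leq\max\{1,b\}$. If $\kappa\leq2$, then \eqref{eqn:count} gives $n\leq3c$. If $\kappa=3$, then $b\geq1$ by Lemma~\ref{lemma:third}(b) with $Z'=Z$. In that case $a\leq b$, and again $n\leq 3c$. \qed

\subsection{The secant variety fills the space}

We prove parts (b) and (c) of Theorem~\ref{thm:cases}. Now $\varepsilon=0$, so $Z=V/F$ has dimension $2c-2$.

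\case{$Q$ is degenerate.}
Polarizing \eqref{eqn:clifford} gives $L_yL_{w}=L_{w^\sharp}L_y$ for $y\in N$ and $w\in F$. So the operators $L_y$ with $y\in N$ anticommute and have square zero, and their common kernel $Z_0$ is nonzero and stable under all $L_w$. By Lemma~\ref{lemma:basic}(c), $L_y\neq0$ for $y\neq0$. Hence $Z_0\neq Z$, and $[p]\notin Z_0$ as $p$ is general. Lemma~\ref{lemma:third}(b) gives
\[
b_0:=\dim Z/([T]+Z_0)\ \leq\ b-\kappa+2 .
\]
By \eqref{eqn:count} it is enough to show that $a\leq b_0$.

We may assume $A\neq0$. Let $L_AZ_i$ be the span of the spaces $L_yZ_i$ with $y\in A$. Interchanging $p_1$ and $p_2$ leaves $A$ and the $L_y$ unchanged, so $L_AZ_1\subseteq Z_2$ and $L_AZ_2\subseteq Z_1$ have the same dimension. Thus both are nonzero.

Suppose $a=1$ and $b_0=0$. Then $L_AZ=L_A[T]\subseteq L_N[p]$ by Lemma~\ref{lemma:basic}(d). So there are $y,y'\in N$ with $0\neq L_y[p]\in Z_1$ and $0\neq L_{y'}[p]\in Z_2$. Writing $[p]=z_1+z_2$ with $z_i\in Z_i$, we get $L_yz_1=0$ and $L_{y'}z_2=0$. Hence
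\[
L_yL_{y'}[p]=-L_{y'}L_yz_1=0,
\]
that is, $y*(y'p)=0$. By Lemma~\ref{lemma:basic}(b), $yp$ and $y'p$ are dependent. This is absurd, since $L_y[p]$ and $L_{y'}[p]$ are independent.

Suppose $a\geq2$. For $y,y'\in A$ the map $\theta(z)=y*(y'z)$ kills $T_3$ by Proposition~\ref{prop:key}. Since $V=T_1+T_3=T_2+T_3$, we get
\[
\theta(V)=\theta(T_1)\cap\theta(T_2)\subseteq (Z_1*t)\cap(Z_2*t)=0 .
\]
So $G(A)=0$, and Lemma~\ref{lemma:adjacent} provides $W^+\subseteq N$. Modulo $kt$ the space $W^+V$ has dimension at least $\dim L_AZ\geq2$. We may therefore choose $\alpha\in U^*$ vanishing on $t$ and on $W^+p$, but not on $W^+V$. The forms $\alpha(y\,\cdot\,)$ with $y\in A$ span a space of dimension $a$. They vanish on $T$, and also on the preimage of $Z_0$ because $\alpha(t)=0$. Hence $a\leq b_0$.

\case{$Q$ is nondegenerate.}
Let $f=\dim F$, so that $n=2c-2+f$. By Lemma~\ref{lemma:clifford}, $Z$ is a module over the Clifford algebra of the nondegenerate form $-Q$ on $x^\perp\subset F$. The simple modules of this algebra have dimension $2^{\lfloor (f-1)/2\rfloor}$; see \cite[Lecture 20]{fh}. So this number divides $2c-2$.

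Suppose $n>3c$, that is, $f\geq c+3$. Then $2^{\lfloor c/2\rfloor}$ divides $c-1$, which happens only for $c=3$ and $c=5$. It follows that $(c,f)$ is $(3,6)$ or $(5,8)$, and that $Z$ is simple. Thus $(y,z)\mapsto L_yz$ is Clifford multiplication from one half-spin module of $(F,Q)$ to the other. In suitable bases of $F$, the source and the target, it is the product $y\cdot z$ of a skew-symmetric $4\times4$ matrix and a vector if $c=3$, and the product $y\cdot z$ of two octonions if $c=5$.

Write $V=F\oplus Z$. For $(y,z)\in X$ we have $2x\,L_yz+z^2\equiv0$ modulo $kt$. Applying a left inverse of the injection $Z\to U/kt$, we find a quadratic map $\varphi\colon Z\to Z$ such that
\[
y\cdot z=\varphi(z)\qquad\text{for all }(y,z)\in X.
\]

Let $c=3$, so that $\dim X=7$. For $z\neq0$ the map $y\mapsto y\cdot z$ has a kernel of dimension 3. So $X$ dominates $Z$, and its general fiber is the whole solution set of $y\cdot z=\varphi(z)$. In particular $z^{\mathsf T}\varphi(z)=0$ identically. By exactness of the Koszul complex, $\varphi(z)=\ell(z)\cdot z$ for a linear map $\ell\colon Z\to F$. After the change of coordinates $y\mapsto y-\ell(z)$, the variety $X$ is the closure of $\{z\neq0,\ y\cdot z=0\}$. This is the cone over $G(2,5)$, which has equations $y\cdot z=0$, $\operatorname{Pf}(y)=0$.

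Let $c=5$, so that $\dim X=11$. Denote the norm of an octonion $z$ by $\nu(z)$ and its conjugate by $z^\dagger$. The map $y\mapsto y\cdot z$ is injective if $\nu(z)\neq0$, and has a kernel of dimension 4 if $z\neq0$ and $\nu(z)=0$. So the image of $X$ is dense in the 7-dimensional cone $\nu=0$, and the general fiber is again the whole solution set. Since $(y\cdot z)\cdot z^\dagger=\nu(z)y$, the cubic map $\varphi(z)\cdot z^\dagger$ vanishes on this cone. Hence it equals $\nu(z)\ell(z)$ with $\ell$ linear, and multiplying by $z$ on the right gives $\varphi(z)=\ell(z)\cdot z$. After the same change of coordinates, $X$ is the closure of $\{z\neq0,\ \nu(z)=0,\ y\cdot z=0\}$. This is the cone over $S_{10}$, which has equations $y\cdot z=0$, $\nu(y)=\nu(z)=0$.

This completes the proof of Theorem~\ref{thm:cases}, and with it that of Theorem~\ref{thm:main}. \qed

\section{Primes of height $c$ in $3c$ variables}\label{section:examples}

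The two exceptions in Theorem~\ref{thm:main} do satisfy its hypotheses. Their Betti diagrams are well known:
\[
\begin{array}{l|rrrr}
 & 0&1&2&3\\ \hline
0&1&-&-&-\\
1&-&5&5&-\\
2&-&-&-&1
\end{array}
\qquad\qquad
\begin{array}{l|rrrrrr}
 & 0&1&2&3&4&5\\ \hline
0&1&-&-&-&-&-\\
1&-&10&16&-&-&-\\
2&-&-&-&16&10&-\\
3&-&-&-&-&-&1
\end{array}
\]
We now show that the bound $3c$ is attained in every height, by a variety of complexes.

\begin{prop}
Let $c\geq2$, let $M=(m_{il})$ be a $2\times c$ matrix of indeterminates, and let $y$ be a column of $c$ further indeterminates. Let $J$ be the ideal of $2\times2$ minors of $M$ in $R=k[M,y]$, and let $f_1,f_2$ be the entries of $My$. Then $I=J+(f_1,f_2)$ is a linearly presented prime of height $c$ whose generators cannot be written in fewer than $3c$ linear forms.
\end{prop}

\begin{proof}
The ideal $I$ defines the complexes $k\to k^c\to k^2$ in which both maps have rank at most one, and it is prime by De Concini and Strickland \cite{ds}. Over each point of the $(c+1)$-dimensional variety of matrices of rank one, $y$ ranges over a space of dimension $c-1$. So $\dim R/I=2c$ and $I$ has height $c$. The partial derivatives of $f_1$ and $f_2$ span all linear forms, so all $3c$ variables are needed.

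The cokernel of $M\colon R(-1)^c\to R^2$ is resolved by the Buchsbaum-Rim complex, and is a torsion-free module of rank one over the domain $R/J$; see \cite[Appendix A2.6]{ei}. Since $m_{1l}f_2-m_{2l}f_1\in J$ for every $l$, it maps onto the nonzero ideal $I/J$ of $R/J$. This map must be an isomorphism, which gives an exact sequence
\[
0\longrightarrow J\longrightarrow I\longrightarrow(\coker M)(-2)\longrightarrow0 .
\]
Both outer terms are generated in degree two with linear relations, so the same holds for $I$.
\end{proof}

Finally, ``prime'' cannot be replaced by ``primary'' in Theorem~\ref{thm:main}, even if the entire resolution is linear. The following ideals extend to arbitrary height the double structure $(x,y)^2+(ax+by)$ which appears throughout \cite{e}.

\begin{example*}
Let $x=(x_1,\ldots,x_c)$ be a row of indeterminates, let $Y$ be a $c\times(c-1)$ matrix of further indeterminates, and put $I=(x)^2+(xY)\subset R=k[x,Y]$. As a module over $R/(x)=k[Y]$, the quotient $(x)/I$ is $(\coker Y)(-1)$. By the Hilbert-Burch theorem it is torsion-free and has a linear resolution. Hence $I$ is $(x)$-primary and has a linear resolution. It has height $c$, yet its generators involve all $c^2$ variables.
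\end{example*}

\end{document}
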